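\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\LL}{ll}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{\bf Hyperfinite laminations and the growth of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous d\'eterminons la croissance minimale des fonctions enti\`eres
mesurables, pour toute action libre de $\C^d$, ce qui r\'esout un
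probl\`eme de B.~Weiss. La r\'eponse est un crit\`ere int\'egral. Un
second crit\`ere d\'ecide quels moments de ces fonctions peuvent \^etre
finis.
\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
In 1997 B.~Weiss asked how slowly a measurable entire function can grow.
For a general free action of $\C$, the least exponent of $\log R$ in
$\log\log M(R)$ was known to lie between $2$ and $3$. We show that it is
$2$, and we find the exact threshold, in every dimension $d$.

\medskip\noindent
(1) Let $\varphi$ be nondecreasing. If
$\int^\infty t\,dt/\varphi(t)<\infty$, then every free probability
preserving action of $\C^d$ is isomorphic to the translation action on a
set of entire functions with $\log\log M(R)=o(\varphi(\log R))$. If the
integral diverges, then no such action has a nonconstant measurable entire
function with $\log\log M(R)=O(\varphi(\log R))$.

\medskip\noindent
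(2) For $\psi$ nondecreasing and regular, a nonconstant measurable entire
function $F$ with $\psi(\log\log|F|)$ integrable exists if and only if
$\int^\infty dt/\psi(t)=\infty$.

\medskip
The existence statements hold for arbitrary Borel probability measures,
invariant or not.
\end{abstract}

\section*{Introduction}

We study entire functions on laminations whose leaves are copies of
$\C^d$, and we ask how small such functions can be. Let $X$ be a standard
Borel space with a free Borel action $(z,x)\mapsto z\cdot x$ of $\C^d$,
$d\geq1$. Its orbits may be regarded as the leaves of a Borel lamination in
the sense of Berm\'udez and Hector \cite{BH}, and this lamination is
hyperfinite \cite{JKL}. Let $\E_d$ be the space of entire functions on
$\C^d$, on which $\C^d$ acts by translation. Three notions will be used
throughout.

\begin{itemize}
\item \emph{Entire function:} a Borel function $F:X\to\C$ such that
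$F_x(z)=F(z\cdot x)$ belongs to $\E_d$ for every $x$. The map
$x\mapsto F_x$ is then Borel and equivariant.

\item \emph{Entire generator:} an entire function for which $x\mapsto F_x$
is injective. It identifies $X$ with an invariant Borel subset of $\E_d$.
Since the action is free, no $F_x$ is constant.

\item \emph{Existence mod$(\mu)$:} given a Borel probability measure $\mu$
on $X$, an object exists mod$(\mu)$ if it exists on an invariant Borel set
$X_0$ with $\mu(X_0)=1$. We do not ask that $\mu$ be invariant or
quasi-invariant.
\end{itemize}

\noindent
Size will be measured by
$$
M_f(R)=\max_{|z|\leq R}|f(z)|,\qquad \LL a=\log\log\max\{a,e\}.
$$

Weiss \cite{W} proved that every free probability preserving action of $\C$
has a nonconstant entire function mod$(\mu)$, and he asked for the minimal
growth of such functions. Buhovsky, Gl\"ucksam, Logunov and Sodin
\cite{BGLS} showed that $\LL M_{F_x}(R)/(\log R)^p\to\infty$ almost surely
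for every $p<2$. They also constructed one particular action for which
every exponent $p>2$ is achieved. For a prescribed action, the best bound
known to us is that of Gl\"ucksam \cite{G1}, who achieved every $p>3$. In
several variables, nonconstant entire functions were constructed by
Gl\"ucksam and Weiss \cite{GW}, and entire generators by Duckworth and
Slutsky \cite{DS}; we know of no growth bound for a general action in that
case.

\medskip
Our main theorem closes the gap between $2$ and $3$, and replaces the
exponent by an exact test which depends neither on the action nor on the
dimension.

\begin{thm}\label{thm:growth}
Let $d\geq1$ and let $\varphi:[0,\infty)\to(0,\infty)$ be nondecreasing.
The following are equivalent:
\begin{enumerate}
\item $\displaystyle\int_1^\infty\frac{t\,dt}{\varphi(t)}<\infty$;
\item for every free Borel action of $\C^d$ on $X$ and every Borel
probability measure $\mu$ on $X$, there is an entire generator $F$
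mod$(\mu)$ such that, for every $x\in X_0$,
$$
\LL M_{F_x}(R)=o\bigl(\varphi(\log R)\bigr)\qquad(R\to\infty);
$$
\item some translation invariant probability measure on $\E_d$ gives
positive mass to the nonconstant functions $f$ with
$\LL M_f(R)=O(\varphi(\log R))$.
\end{enumerate}
\end{thm}

Thus every free action has a generator with $\LL M(R)$ of order at most
$(\log R)^2(\log\log R)^{1+\varepsilon}$, whereas no probability preserving
action has a nonconstant entire function with $\LL M(R)$ of order
$(\log R)^2\log\log R$. The measure cannot be dispensed with in (2):
Slutsky, Sodin and Wennman \cite{SSW} showed that, already for $d=1$, there
are free Borel actions for which no growth bound holds on all orbits.

The implication (2)$\Rightarrow$(3) is immediate. Apply (2) to a free
linear flow on a torus with its Haar measure, and push the measure forward
by $x\mapsto F_x$.

For (1)$\Rightarrow$(2) we use the scheme by which Berm\'udez and Hector
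\cite{BH} build a covering map on a hyperfinite lamination by planes. They
exhaust the leaves by an increasing sequence of Borel sets with compact
components, put a map of a simple kind on each component, and extend from
one stage to the next. Here the simple maps are polynomials, the extension
is approximate, and its cost has to be counted. To keep the cost low we
give up the nested towers of \cite{W,G1}. We take unrelated Voronoi
tessellations, one at each scale $2^n$, and obtain the filtration by
deleting thin walls. Each step then joins a bounded number of polynomials.
If the walls of scale $2^n$ have relative width $1/m_n$, this step adds
$O(m_n)$ to the logarithm of the degree, and the only serious constraint is
$\sum1/m_n<\infty$. Corridors of summable relative width already appear in
the example of \cite{BGLS}, and cutting along real hyperplanes is used in
\cite{GW}.

For (3)$\Rightarrow$(1) we combine the maximal ergodic theorem with a
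doubling argument for subharmonic functions. That argument goes back to
Domar \cite{D}; related deterministic estimates are in \cite{BGLS,G2}.

\medskip
The test concerns upper limits. For lower limits the threshold is slightly
different.

\begin{thm}\label{thm:liminf}
For every translation invariant probability measure on $\E_d$, almost every
nonconstant $f$ satisfies
$$
\lim_{R\to\infty}\frac{\LL M_f(R)}{(\log R)^2}=\infty .
$$
On the other hand, if $\omega(t)\to\infty$ as $t\to\infty$, then every free
Borel action of $\C^d$ has, mod$(\mu)$ for any $\mu$, an entire generator
with
$$
\liminf_{R\to\infty}\frac{\LL M_{F_x}(R)}{\omega(\log R)(\log R)^2}=0
\qquad(x\in X_0).
$$
\end{thm}

One may also ask about the distribution of $|F|$ itself. It is shown in
\cite{BGLS} that $(\LL|F|)^{1+\varepsilon}$ is never integrable, and that
for one particular action $\LL|F|$ can have a tail of order $1/t$. By
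letting the walls taper, we obtain the exact condition.

\begin{thm}\label{thm:moment}
Let $d\geq1$ and let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing, with
$\psi(t+1)/\psi(t)\to1$. The following are equivalent:
\begin{enumerate}
\item $\displaystyle\int_0^\infty\frac{dt}{\psi(t)}=\infty$;
\item for every free Borel action of $\C^d$ on $X$ and every Borel
probability measure $\mu$ on $X$, there is an entire generator $F$
mod$(\mu)$ with $\int\psi(\LL|F|)\,d\mu<\infty$;
\item some translation invariant probability measure $\nu$ on the
nonconstant entire functions satisfies
$\int\psi(\LL|f(0)|)\,d\nu<\infty$.
\end{enumerate}
\end{thm}

In particular $\LL|F|$ can be integrable, for every free action. As before,
(2)$\Rightarrow$(3) is immediate. The generators of
Theorems~\ref{thm:growth} and~\ref{thm:moment} come from different choices
of parameters in one construction, and we do not claim that a single
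function has both properties.

\section{Compact filtrations}

We fix the action on $X$ and the measure $\mu$. We write $\B(z,r)$ for the
closed ball of $\C^d$ and $\D$ for the closed unit disc of $\C$. The letter
$C$ denotes constants that depend only on $d$.

\subsection{Nets}

An \emph{$r$-net} of $\C^d$ is a set whose points are at mutual distance at
least $r$ and which meets every closed ball of radius $r$. By comparison of
volumes, it has at most $(2k+1)^{2d}$ points in a closed ball of radius
$kr$. For $T\subset X$ put $\Lambda_T(x)=\{z\in\C^d: z\cdot x\in T\}$, so
that $\Lambda_T(z\cdot x)=\Lambda_T(x)-z$.

If $T$ is Borel and the sets $\Lambda_T(x)$ are countable, then their
points can be listed by Borel functions of $x$, by the Lusin--Novikov
theorem \cite[18.10]{K2}. All the sets and functions constructed below are
Borel for this reason. The next lemma is well known; see \cite{JKL,S}.

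\begin{lem}\label{lem:net}
For every $r>0$ there is a Borel set $T\subset X$ such that $\Lambda_T(x)$
is an $r$-net for every $x$.
\end{lem}

\begin{proof}
By Kechris's theorem on lacunary sections \cite{K1}, there is a Borel set
$T^0$ such that each $\Lambda_{T^0}(x)$ is nonempty and has its points at
mutual distance at least $r$. Let $(q_i)$ be dense in $\C^d$. Obtain
$T^{i+1}$ from $T^i$ by adding those points of $q_i\cdot T^0$ whose
distance to $T^i$ along the leaf is at least $r$. In $T=\bigcup T^i$ the
separation persists. The set $\bigcup q_i\cdot T^0$ is dense in every leaf,
and each of its points is at distance less than $r$ from $T$. Hence every
point is at distance at most $r$ from $T$.
\end{proof}

\subsection{Walls}\label{sec:walls}

Let $(m_n)_{n\geq1}$ be positive integers such that
\begin{equation}\label{eq:m}
\sum_n\frac1{m_n}<\infty,\qquad m_n=O(2^{n/2}).
\end{equation}
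Put $r_n=2^n$ and $w_n=r_n/m_n$. For $n\geq0$ let $T_n$ be given by
Lemma~\ref{lem:net} with $r=r_n$, and write $\Lambda_n=\Lambda_{T_n}$. No
relation between the different $T_n$ is required.

The \emph{walls of level $n$} form the closed set
$$
W_n(x)=\bigcup_{\lambda\neq\lambda'\in\Lambda_n(x)}
\bigl\{z:\ |z-\lambda|=|z-\lambda'|\leq6r_n\bigr\}.
$$
It contains every point that has two nearest points in $\Lambda_n(x)$. Put
$h_n(x)=\dist(0,W_n(x))$. Then $h_n(z\cdot x)=\dist(z,W_n(x))$, so $h_n$ is
$1$-Lipschitz along the leaves.

To two distinct points $\lambda,\lambda'$ of $\C^d$ we attach the complex
affine function
$$
\ell^{\,n}_{\lambda\lambda'}(z)=\frac1{5r_n}
\Bigl\langle z-\frac{\lambda+\lambda'}2,\
\frac{\lambda-\lambda'}{|\lambda-\lambda'|}\Bigr\rangle ,
$$
the Hermitian product being linear in its first variable. The number
$5r_n\re\ell^{\,n}_{\lambda\lambda'}(z)$ is the signed distance from $z$ to
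the bisector of $\lambda$ and $\lambda'$, positive on the side of
$\lambda$. The value $\ell^{\,n}_{\lambda\lambda'}(z)$ is unchanged when
$\lambda,\lambda',z$ are translated together.

Let $\mathcal P_n(x)$ be the set of ordered pairs of distinct points of
$\Lambda_n(x)\cap\B(0,5r_n)$. For such a pair
$\ell^{\,n}_{\lambda\lambda'}(0)\in\D$. Moreover
\begin{equation}\label{eq:far}
h_n(x)\geq w_n\quad\Longrightarrow\quad
|\re\ell^{\,n}_{\lambda\lambda'}(0)|\geq\frac1{5m_n}
\ \text{ for all }(\lambda,\lambda')\in\mathcal P_n(x).
\end{equation}
Indeed, a point of the bisector at distance less than $w_n\leq r_n$ from
$0$ would belong to $W_n(x)$.

Finally, given bounded Borel functions $\Gamma_n:\C\to[0,\infty)$ vanishing
outside $\D$, put
$$
\gamma_n(x)=\sum_{(\lambda,\lambda')\in\mathcal P_n(x)}
\Gamma_n\bigl(\ell^{\,n}_{\lambda\lambda'}(0)\bigr).
$$
Integrals of $\Gamma_n$ are taken with respect to area.

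\begin{lem}\label{lem:shift}
The sets $T_n$ can be chosen so that, for every $n\geq1$,
$$
\mu\{h_n\leq3w_n\}\leq\frac C{m_n},\qquad
\int_X\gamma_n\,d\mu\leq C\int_{\D}\Gamma_n .
$$
\end{lem}

\begin{proof}
Start with any $T_n$, fix $x$, and let $v$ be uniformly distributed in
$\B(0,r_n)$. If $h_n(v\cdot x)\leq3w_n$, then $v$ is within $3w_n$ of the
bisector of two points of $\Lambda_n(x)\cap\B(0,10r_n)$. There are at most
$C$ such bisectors, so this event has probability at most
$Cw_n/r_n=C/m_n$.

Likewise, $\gamma_n(v\cdot x)$ is at most the sum of
$\Gamma_n(\ell^{\,n}_{\lambda\lambda'}(v))$ over the pairs of distinct
points of $\Lambda_n(x)\cap\B(0,6r_n)$. The law of each
$\ell^{\,n}_{\lambda\lambda'}(v)$ has a density bounded by $C$. So the mean
of $\gamma_n(v\cdot x)$ is at most $C\int\Gamma_n$.

Now integrate in $x$. By Fubini's theorem and Markov's inequality, there is
a vector $v$ for which both $\mu\{x:h_n(v\cdot x)\leq3w_n\}$ and
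$\int\gamma_n(v\cdot x)\,d\mu(x)$ are at most three times these bounds.
Replace $T_n$ by $(-v)\cdot T_n$.
\end{proof}

\subsection{The filtration}

We choose the $T_n$ as in Lemma~\ref{lem:shift}, and we define
$$
X_0=\Bigl\{x:\ \liminf_{n\to\infty}\frac{h_n(x)}{w_n}>2\Bigr\},\qquad
B_n=\{x\in X_0:\ h_k(x)\geq w_k\text{ for all }k\geq n\}.
$$
The increasing sequence $B_n$ plays the part of the compact filtrations of
\cite{BH}.

\begin{prop}\label{prop:filt}
The set $X_0$ is invariant and $\mu(X_0)=1$. In addition:
\begin{itemize}
\item[i)] each connected component of the trace of $B_n$ on a leaf is
compact, and all its points have the same unique nearest point in $T_n$;
\item[ii)] for every $x\in X_0$ and all sufficiently large $R$, we have
$\B(0,R)\cdot x\subset B_{\lfloor3\log R\rfloor}$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:m}, $w_k\geq c\,2^{k/2}$ for some $c>0$. Since $h_k$ is
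$1$-Lipschitz along the leaves and $w_k\to\infty$, the set $X_0$ is
invariant. It has full measure by Lemma~\ref{lem:shift} and the
Borel--Cantelli lemma.

The trace of $B_n$ on a leaf is closed and avoids the walls of level $n$.
Each of its components therefore lies in one open Voronoi cell of
$\Lambda_n$, which gives (i).

For (ii), note that $\frac32\log2>1$. Thus for large $R$ and all
$k\geq\lfloor3\log R\rfloor$ we have $w_k\geq R$ and $h_k(x)\geq2w_k$.
Hence $h_k\geq w_k$ on $\B(0,R)\cdot x$.
\end{proof}

\section{Entire generators}

\subsection{Schedules}

Let $\sigma(\zeta)$ equal $1$ for $\re\zeta>0$ and $0$ for $\re\zeta<0$.
Put $N=7^{2d}$. We fix an integer $\kappa\geq2^{11d}$, depending only on
$d$, and large enough for the finitely many inequalities in which its size
is invoked below.

\begin{defn}
A \emph{schedule} consists, for each $n\geq1$, of positive integers $m_n$
and $L_n$, a polynomial $s_n$ in one variable, and an open set $U_n$ with
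$$
[-i,i]\subset U_n\subset\{\zeta\in\C:\ |\re\zeta|<1/(5m_n)\}.
$$
Writing $A_n=\kappa nL_n$, we require:
\begin{itemize}
\item[(S1)] the sequence $(m_n)$ satisfies \eqref{eq:m};
\item[(S2)] $|s_n-\sigma|\leq e^{-A_n}$ on $\D\setminus U_n$;
\item[(S3)] $L_1\geq\kappa$ and
$L_{n+1}\geq\kappa\max\{A_n,\ \deg s_n,\ \log\max_{\D}|s_n|\}$.
\end{itemize}
\end{defn}

Note that $L_{n+1}\geq\kappa^2nL_n$ and $L_n\geq\kappa^n$. This section is
devoted to the following theorem, which reduces both existence statements
to a question in one variable.

\begin{thm}\label{thm:gen}
Let a schedule be given, and let $\psi:[0,\infty)\to[1,\infty)$ be
nondecreasing. Define
$$
\Gamma_n(\zeta)=
\psi\Bigl(\log\bigl(\kappa\max\{A_n,\log|s_n(\zeta)|\}\bigr)\Bigr)
\quad\text{for }\zeta\in U_n\cap\D,
$$
and $\Gamma_n=0$ elsewhere. Then there is an entire generator $F$
mod$(\mu)$ such that:
\begin{itemize}
\item[a)] $\LL M_{F_x}(R)\leq\log(2L_{\lfloor3\log R\rfloor})$ for every
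$x\in X_0$ and all sufficiently large $R$;
\item[b)] $\displaystyle\int\psi(\LL|F|)\,d\mu\leq
\psi(0)+C\sum_n\int_{\D}\Gamma_n$.
\end{itemize}
\end{thm}

We use the nets and the filtration of Section~1 for these $m_n$ and
$\Gamma_n$.

\subsection{Labels}

The labels serve only to make $x\mapsto F_x$ injective. Fix a Borel
injection $\beta:X\to\{0,1\}^{\N}$, and let $\beta_n(x)$ be the word formed
by the first $n$ digits of $\beta(x)$. For $\lambda\in\C^d=\R^{2d}$, let
$[\lambda]_n$ be the half-open dyadic cube of side $2^{-n}$ that contains
$\lambda$. The \emph{record} of $t\in T_n$ is the finite set
$$
\bigl\{([\lambda]_n,\ \beta_n(\lambda\cdot t)):\
\lambda\in\Lambda_0(t),\ |\lambda|\leq2r_n\bigr\}.
$$
It is a subset of a fixed set with at most
$2^{2d(2n+3)+n}\leq2^{11dn}\leq L_n$ elements, so there are fewer than
$e^{L_n}$ possible records. We assign to them numbers in $[1,2]$ at mutual
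distance at least $e^{-L_n}$, and we call $a_n(t)$ the number assigned to
the record of $t$. Put
$$
\Theta_n^t(z)=e^{-L_n}\,a_n(t)\sum_{j=1}^d(z_j/r_n)^{L_n}.
$$
Then $|\Theta_n^t|\leq2e^{-L_n}$ on $\B(0,r_n)$.

\subsection{Extension of polynomials}

We define polynomials $P_n^t=Q_n^t+\Theta_n^t$ on $\C^d$, for $n\geq1$ and
$t\in T_n$, by induction. The variable $z$ stands for the point $z\cdot t$.
Put $Q_1^t=0$. For $t\in T_{n+1}$ put
$\Lambda=\Lambda_n(t)\cap\B(0,3r_n)$, a set with at most $N$ points, and
\begin{equation}\label{eq:glue}
Q_{n+1}^t(z)=\sum_{\lambda\in\Lambda}P_n^{\lambda\cdot t}(z-\lambda)
\prod_{\lambda'\in\Lambda\setminus\{\lambda\}}
s_n\bigl(\ell^{\,n}_{\lambda\lambda'}(z)\bigr).
\end{equation}
The coefficients are Borel functions of $t$. For $x\in X$, write
$x=z\cdot t$ with $t\in T_n$ and $|z|$ minimal, breaking ties by the
lexicographic order on $z\in\R^{2d}$. Then $|z|\leq r_n$, and we put
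$$
F_n(x)=P_n^t(z).
$$

We say that $x$ is \emph{exposed at level $n$} if
$\ell^{\,n}_{\lambda\lambda'}(0)\in U_n$ for some pair
$(\lambda,\lambda')\in\mathcal P_n(x)$. By \eqref{eq:far}, this does not
happen when $h_n(x)\geq w_n$. Put $\delta_n=e^{-10nL_n}$, so that
$\sum_{k\geq n}\delta_k\leq2\delta_n<\frac12$.

\begin{lem}\label{lem:ext}
For every $n\geq1$:
\begin{itemize}
\item[i)] $\deg Q_n^t\leq L_n-2$, and $|P_n^t|\leq e^{L_n}$ on
$\B(0,r_n)$;
\item[ii)] if $x$ is not exposed at level $n$, then
$|F_{n+1}(x)-F_n(x)|\leq\delta_n$;
\item[iii)] if $x$ is exposed at level $n$, then
$\psi\bigl(\LL(|F_{n+1}(x)|+1)\bigr)\leq\gamma_n(x)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The case $n=1$ is clear. Assume (i) for $n$, and let $t\in T_{n+1}$ and
$|z|\leq r_{n+1}=2r_n$. If $p$ is a polynomial of degree at most $L$, then
$\max_{\B(0,5r)}|p|\leq5^L\max_{\B(0,r)}|p|$. To see this, restrict $p$ to
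a complex line through $0$ and apply the maximum principle to
$\zeta^{-L}p(\zeta)$ outside a disc. Since $|z-\lambda|\leq5r_n$ for
$\lambda\in\Lambda$, we obtain
\begin{equation}\label{eq:old}
|P_n^{\lambda\cdot t}(z-\lambda)|\leq(5e)^{L_n}\leq e^{3L_n}.
\end{equation}
All the numbers $\ell^{\,n}_{\lambda\lambda'}(z)$ in \eqref{eq:glue} lie in
$\D$. By (S3), for $\kappa$ large,
\begin{align*}
\deg Q_{n+1}^t&\leq L_n+NL_{n+1}/\kappa\leq L_{n+1}-2,\\
\log|Q_{n+1}^t(z)|&\leq\log N+3L_n+NL_{n+1}/\kappa\leq L_{n+1}/2 .
\end{align*}
Adding $\Theta_{n+1}^t$ gives (i) for $n+1$.

\medskip\noindent
(ii) Write $x=z\cdot t$ as in the definition of $F_{n+1}(x)$. For distinct
$\lambda,\lambda'\in\Lambda$, the pair $(\lambda-z,\lambda'-z)$ belongs to
$\mathcal P_n(x)$. Hence
$\ell^{\,n}_{\lambda\lambda'}(z)\in\D\setminus U_n$, and in particular $z$
is not on the bisector of $\lambda$ and $\lambda'$. A point of
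$\Lambda_n(t)$ nearest to $z$ has norm at most $3r_n$. It therefore belongs
to $\Lambda$ and is unique; call it $\lambda_*$. Then
$F_n(x)=P_n^{\lambda_*\cdot t}(z-\lambda_*)$.

By (S2), each factor $s_n(\ell^{\,n}_{\lambda\lambda'}(z))$ is within
$e^{-A_n}$ of $0$ or of $1$. For $\lambda=\lambda_*$ all the factors are
close to $1$. For $\lambda\neq\lambda_*$ the factor with
$\lambda'=\lambda_*$ is close to $0$. Thus the product in \eqref{eq:glue}
is within $2^Ne^{-A_n}$ of $1$ in the first case, and of $0$ in the second.
With \eqref{eq:old} this gives, for $\kappa$ large,
$$
|F_{n+1}(x)-F_n(x)|\leq N2^Ne^{3L_n-\kappa nL_n}+2e^{-L_{n+1}}\leq\delta_n .
$$

\noindent
(iii) Let $\theta$ be the largest value of
$\max\{A_n,\log|s_n(\ell^{\,n}_{\lambda\lambda'}(0))|\}$ over the pairs of
$\mathcal P_n(x)$ with $\ell^{\,n}_{\lambda\lambda'}(0)\in U_n$. For the
other pairs, $|s_n(\ell^{\,n}_{\lambda\lambda'}(0))|\leq2$. So every factor
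$s_n$ occurring in $F_{n+1}(x)$ has modulus at most $e^\theta$, and
$$
|F_{n+1}(x)|+1\leq Ne^{3L_n+N\theta}+2\leq e^{\kappa\theta}
$$
for $\kappa$ large. Finally, $\psi(\log(\kappa\theta))$ is one of the terms
of the sum $\gamma_n(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}

\subsubsection{Convergence and growth.}
A point of $B_n$ is not exposed at any level $k\geq n$. By
Lemma~\ref{lem:ext}(ii), the limit $F=\lim F_k$ exists on $X_0$ and
\begin{equation}\label{eq:limit}
|F-F_n|\leq2\delta_n\quad\text{on }B_n .
\end{equation}
Let $x\in X_0$, let $R$ be large, and put $n=\lfloor3\log R\rfloor$. By
Proposition~\ref{prop:filt}, the ball $\B(0,R)\cdot x$ lies in $B_k$ for
every $k\geq n$, and $F_k$ is given on it by a single polynomial. These
polynomials converge uniformly on the ball, so $F_x$ is entire. Moreover
$M_{F_x}(R)\leq e^{L_n}+1\leq e^{2L_n}$, which is (a).

\subsubsection{Moments.}
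A point $x\in X_0$ is exposed at finitely many levels. If there is no such
level, then $|F(x)|\leq|F_1(x)|+2\delta_1\leq1$. Otherwise let $n$ be the
last one. Then $|F(x)|\leq|F_{n+1}(x)|+1$, and Lemma~\ref{lem:ext}(iii)
applies. In both cases
$$
\psi(\LL|F(x)|)\leq\psi(0)+\sum_n\gamma_n(x),
$$
and (b) follows from Lemma~\ref{lem:shift}.

\subsubsection{Injectivity.}
Let $x,y\in X_0$ satisfy $F_x=F_y$. Take $n$ so large that the unit balls
around $x$ and $y$ lie in $B_n$. Write $x=z\cdot t$ and $y=z'\cdot t'$ with
$t,t'\in T_n$ nearest, and put $L=L_n$. For $|u|\leq1$ we have
$F_n(u\cdot x)=P_n^t(z+u)$. Since $\deg Q_n^t\leq L-2$, the coefficients of
$u_j^L$ and of $u_j^{L-1}$ in this polynomial are
$$
e^{-L}r_n^{-L}\,a_n(t)\qquad\text{and}\qquad
e^{-L}r_n^{-L}\,L\,a_n(t)\,z_j .
$$
By \eqref{eq:limit} and Cauchy's inequalities, they differ from the
corresponding Taylor coefficients of $F_x$ by at most $2\delta_n$. The same
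holds for $y$. Hence $|a_n(t)-a_n(t')|$ and $|a_n(t)z_j-a_n(t')z'_j|$ are
both at most
$$
4\delta_ne^Lr_n^L\leq4e^{-8nL}<e^{-L}.
$$
So $t$ and $t'$ have the same record, and $|z-z'|\leq\sqrt d\,e^{-L_n}$.

Fix $\lambda\in\Lambda_0(x)$ with $|\lambda|\leq1$. Then
$\lambda+z\in\Lambda_0(t)$ and $|\lambda+z|\leq2r_n$. Since the records
agree, there is $\lambda'\in\Lambda_0(t')$ with
$[\lambda']_n=[\lambda+z]_n$ and
$\beta_n(\lambda'\cdot t')=\beta_n(\lambda\cdot x)$. The vector
$\lambda_n=\lambda'-z'$ belongs to $\Lambda_0(y)$, it satisfies
$\beta_n(\lambda_n\cdot y)=\beta_n(\lambda\cdot x)$, and
$\lambda_n\to\lambda$ as $n\to\infty$. The set $\Lambda_0(y)$ is closed and
discrete, so $\lambda_n=\lambda$ for large $n$. Thus
$\beta(\lambda\cdot y)=\beta(\lambda\cdot x)$, and $x=y$. This proves
Theorem~\ref{thm:gen}. \qed

\section{Straight and tapered corridors}

\subsection{Step polynomials}

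The schedules will be provided by the next proposition, whose proof is
postponed to Section~\ref{sec:step}. Call a sequence of positive numbers
$(\eta_j)_{j\geq0}$ a \emph{profile} if
$$
\eta_0\leq\tfrac14,\qquad\eta_j/2\leq\eta_{j+1}\leq\eta_j,\qquad
\sum_j\eta_j=\infty .
$$
Put $y_0=0$ and $y_j=\eta_0+\dots+\eta_{j-1}$, and let $J$ be the least
integer with $y_J\geq3$. For $0\leq j<J$, let $V_j$ be the union of the two
open discs of radius $4\eta_j$ centred at $\pm iy_{j+1}$. The
\emph{corridor} of the profile is $V=\bigcup_{j<J}V_j$. It contains the
segment $[-iy_J,iy_J]$ and lies in the strip $|\re\zeta|<4\eta_0$.

\begin{prop}\label{prop:step}
For every profile and every $A\geq1/\eta_0$ there is a polynomial $s$ such
that:
\begin{itemize}
\item[i)] $|s-\sigma|\leq e^{-A}$ on $\D\setminus V$;
\item[ii)] $\log|s(\zeta)|\leq10^{j+3}A$ if $\zeta\in\D\cap V$ and $j$ is
the largest index with $\zeta\in V_j$;
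\item[iii)] $\deg s$ and $\log\max_{\D}|s|$ are at most $10^{J+1}A$.
\end{itemize}
\end{prop}

\subsection{Proof of (1)$\Rightarrow$(2) in Theorem \ref{thm:growth}}

We first choose the widths.

\begin{lem}\label{lem:widths}
Let $\varphi$ be nondecreasing with $\int_1^\infty t\,dt/\varphi(t)<\infty$.
There is a nondecreasing sequence of positive integers $m_n\leq n^2$ with
$\sum1/m_n<\infty$ and $nm_n=o(\varphi(n/3))$.
\end{lem}

\begin{proof}
By monotonicity, $\sum_{k\geq0}4^k/\varphi(2^k/3)<\infty$. Choose positive
numbers $c_k\to\infty$ such that $\sum c_k4^k/\varphi(2^k/3)$ still
converges, and put
$$
\varepsilon_n=\frac1{n^2}+\sum_{k:\ 2^{k+1}>n}\frac{c_k2^k}{\varphi(2^k/3)} .
$$
This sequence is nonincreasing, and it is summable by exchange of the two
sums. For $2^k\leq n<2^{k+1}$ we have
$\varepsilon_n\geq c_kn/(2\varphi(n/3))$. Take
$m_n=\lceil1/\varepsilon_n\rceil$.
\end{proof}

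With these $m_n$, define
$$
L_1=\kappa m_1,\qquad L_{n+1}=\kappa^2\,10^{61m_{n+1}}\,nL_n .
$$
Apply Proposition~\ref{prop:step} to the constant profile
$\eta_j=1/(20m_n)$, for which $J=60m_n$, and to $A=A_n$. This is allowed,
since $A_n\geq\kappa L_n\geq20m_n$. Let $s_n$ be the resulting polynomial
and $U_n$ the corridor. Conditions (S1) and (S2) hold, and (S3) follows
from (iii) because $60m_n+1\leq61m_{n+1}$. We thus have a schedule.

Since $m_n$ is nondecreasing and $\sum1/m_n<\infty$, we have $n=O(m_n)$.
Therefore
$$
\log L_n=O(nm_n+n\log n)=O(nm_n)=o(\varphi(n/3)).
$$
Apply Theorem~\ref{thm:gen}(a), with $\psi=1$. For
$n=\lfloor3\log R\rfloor$ we have $\varphi(n/3)\leq\varphi(\log R)$, and so
$\LL M_{F_x}(R)=o(\varphi(\log R))$. \qed

\medskip
The second assertion of Theorem~\ref{thm:liminf} follows. Choose
$1\leq t_1<t_2<\cdots$ tending to infinity with $\omega(t_k)\geq2^k$. Put
$\varphi=2t_1^2$ on $[0,t_1]$ and $\varphi=2^kt_k^2$ on $(t_{k-1},t_k]$ for
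$k\geq2$. Then $\varphi$ is nondecreasing and
$\int t\,dt/\varphi(t)\leq\sum2^{-k}$. The generator just constructed
satisfies $\LL M_{F_x}(e^{t_k})=o(\omega(t_k)t_k^2)$.

\subsection{Proof of (1)$\Rightarrow$(2) in Theorem \ref{thm:moment}}

Put $m_n=n^2$ and $L_1=\kappa$, and suppose that $L_n$ has been chosen. Let
$\varepsilon=1/(20n^2)$. The hypothesis $\psi(t+1)/\psi(t)\to1$ implies
that $\log\psi(t)=o(t)$. We can therefore choose $A\geq A_n$ so large that,
with $\tau=\log(10^3\kappa A)$,
$$
\psi(\tau)\leq\varepsilon A,\qquad
\psi(t+\log10)\leq2\psi(t)\quad\text{for all }t\geq\tau .
$$
Put
$$
\eta_j=\frac{\varepsilon}{\psi(\tau+j\log10)} .
$$
This is a profile, the divergence of $\sum\eta_j$ being that of
$\int dt/\psi(t)$. Also $A\geq1/\eta_0$ and $4\eta_0\leq1/(5m_n)$. Let
$s_n$ be given by Proposition~\ref{prop:step}, let $U_n$ be the corridor,
and let $L_{n+1}$ be any integer that satisfies (S3). This defines a
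schedule.

If $\zeta\in\D\cap U_n$ and $j$ is the largest index with $\zeta\in V_j$,
then $\Gamma_n(\zeta)\leq\psi(\tau+j\log10)=\varepsilon/\eta_j$ by
Proposition~\ref{prop:step}(ii). The area of $V_j$ is at most
$32\pi\eta_j^2$. Hence
$$
\int_{\D}\Gamma_n\leq32\pi\varepsilon\sum_{j<J}\eta_j
\leq128\pi\varepsilon=O(n^{-2}),
$$
and Theorem~\ref{thm:gen}(b) concludes the proof. \qed

\section{Invariant measures}

We now prove the implications (3)$\Rightarrow$(1) and the first assertion
of Theorem~\ref{thm:liminf}. Let $\nu$ be a translation invariant
probability measure on $\E_d$.

\subsection{Reduction to one variable}

If $\partial_jf$ is not identically zero, its zero set has Lebesgue measure
zero. By invariance and Fubini's theorem,
$\nu\{\partial_jf\not\equiv0,\ \partial_jf(0)=0\}=0$. Thus almost every
nonconstant $f$ has a nonconstant restriction to at least one coordinate
axis. The law of the restriction to a given axis is a translation invariant
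measure on $\E_1$. Restriction preserves $f(0)$ and does not increase
$M_f(R)$. It is therefore enough to treat $d=1$. After conditioning on an
invariant set, we may also assume that $\nu$ is carried by the nonconstant
functions.

\subsection{Doubling radii}

For $k\geq1$ put
$$
Y_k=\{f:\ e^{k-1}<\log|f(0)|\leq e^{k+1}\},\qquad p_k=\nu(Y_k),\qquad
b_k=\sum_{j\leq k}\sqrt{p_j}.
$$
A function belongs to at most two of the sets $Y_k$, so $\sum p_k\leq2$. By
Hardy's inequality,
\begin{equation}\label{eq:hardy}
\sum_k(b_k/k)^2\leq4\sum_kp_k<\infty .
\end{equation}

Let $D_k(f)$ be the distance from $0$ to the set $\{\log|f|\geq e^k\}$,
which is nonempty by Liouville's theorem. The sequence $D_k$ is
nondecreasing and tends to infinity, and
\begin{equation}\label{eq:Dk}
\LL M_f(R)\geq k\iff R\geq D_k .
\end{equation}
Put $\Delta_k=1-D_k/D_{k+1}$ if $D_k>0$, and $\Delta_k=0$ otherwise. Let
$S_k=\Delta_1+\dots+\Delta_k$.

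We use Wiener's maximal inequality \cite{Wi}: for a probability preserving
action of $\R^2$ and a measurable set $Y$, the points whose orbit spends a
proportion greater than $\alpha$ of some disc centred at $0$ in $Y$ form a
set of measure at most $C\nu(Y)/\alpha$.

\begin{lem}\label{lem:double}
For all $k\geq1$ and $\alpha>0$,
$$
\nu\{\Delta_k>\alpha\}\leq\frac{Cp_k}{\alpha^2},\qquad
\nu\{S_k>\alpha\}\leq\frac{Cb_k^2}{\alpha^2}.
$$
For almost every $f$ there is a constant $K(f)$ such that
\begin{equation}\label{eq:logD}
\log D_k\leq K(f)+2S_k\quad\text{for all }k .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $D_k>0$, and let $u=\log^+|f|$. There is a point $z_0$ with
$|z_0|=D_k$ and $u(z_0)=e^k$. The disc with centre $z_0$ and radius
$D_{k+1}-D_k>0$ lies in $\B(0,D_{k+1})$, where $u\leq e^{k+1}$. Let
$\theta$ be the proportion of the smaller disc on which $u>e^{k-1}$. As $u$
is subharmonic,
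$$
e^k\leq\theta e^{k+1}+(1-\theta)e^{k-1},
$$
whence $\theta\geq1/(e+1)>1/4$. So the translate $f(\cdot+z)$ lies in $Y_k$
for a proportion at least $\Delta_k^2/4$ of the points
$z\in\B(0,D_{k+1})$. The maximal inequality gives the first estimate.

It follows that, for any measurable set $G$,
$$
\int_G\Delta_j\,d\nu\leq
\int_0^\infty\min\{\nu(G),\,Cp_j/\alpha^2\}\,d\alpha
=2\sqrt{Cp_j\,\nu(G)} .
$$
Take $G=\{S_k>\alpha\}$ and sum over $j\leq k$. This gives
$\alpha\,\nu(G)\leq2b_k\sqrt{C\nu(G)}$, which is the second estimate.

Finally, $\sum_k\nu\{\Delta_k>1/2\}<\infty$. Almost surely, then, for all
large $k$ we have $D_k>0$ and
$\log D_{k+1}-\log D_k=-\log(1-\Delta_k)\leq2\Delta_k$. This proves
\eqref{eq:logD}.
\end{proof}

\subsection{Proof of (3)$\Rightarrow$(1) in Theorem \ref{thm:growth}}

By (3) and Lemma~\ref{lem:double}, there are $K\geq1$ and a set $G$ with
$\nu(G)>0$ such that every $f\in G$ satisfies
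$$
\LL M_f(R)\leq K\varphi(\log R)\quad(R\geq e^K),\qquad
\log D_k\leq K+2S_k\quad(k\geq1).
$$
By Lemma~\ref{lem:double} again, there is $K'$ such that
$\nu\{S_k>K'b_k\}<\nu(G)$ for every $k$. Put $t_k=K+2K'b_k$. For each $k$
there is thus some $f\in G$ with $D_k(f)\leq e^{t_k}$. Applying
\eqref{eq:Dk} to this function at $R=e^{t_k}$, we find
$$
k\leq K\varphi(t_k).
$$
The sequence $t_k$ is nondecreasing, and by this inequality it tends to
infinity. Using $1/k=\sum_{j\geq k}1/(j(j+1))$, we obtain
$$
\int_{t_1}^\infty\frac{t\,dt}{\varphi(t)}
\leq\frac K2\sum_k\frac{t_{k+1}^2-t_k^2}{k}
\leq\frac K2\sum_j\frac{t_{j+1}^2}{j(j+1)} .
$$
The last series converges by \eqref{eq:hardy}. \qed

\subsection{End of the proofs of Theorems \ref{thm:liminf} and
\ref{thm:moment}}

Since $b_k$ is nondecreasing, \eqref{eq:hardy} implies
$\sum_jb_{2^j}^2/2^j<\infty$. By Lemma~\ref{lem:double}, the series
$\sum_j\nu\{S_{2^j}>\varepsilon2^{j/2}\}$ converges for every
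$\varepsilon>0$. Hence $S_k=o(\sqrt k)$ almost surely, and
$\log D_k=o(\sqrt k)$ by \eqref{eq:logD}. For
$k=\lfloor\LL M_f(R)\rfloor+1$ we have $R<D_k$ by \eqref{eq:Dk}. Therefore
$(\log R)^2=o(\LL M_f(R))$, which completes the proof of
Theorem~\ref{thm:liminf}.

\medskip
Now assume (3) of Theorem~\ref{thm:moment}. As $D_k\to\infty$, inequality
\eqref{eq:logD} shows that $S_k\to\infty$ almost surely. By
Lemma~\ref{lem:double} this forces $\sum\sqrt{p_k}=\infty$. On the other
hand $\LL|f(0)|\geq k-1$ on $Y_k$, so that
$$
\sum_kp_k\,\psi(k-1)\leq2\int\psi(\LL|f(0)|)\,d\nu<\infty .
$$
By the Cauchy--Schwarz inequality, $\sum_k1/\psi(k-1)=\infty$. Since $\psi$
is monotone, this is (1). \qed

\section{Existence of step polynomials}\label{sec:step}

It remains to prove Proposition~\ref{prop:step}. The method is Runge's
displacement of poles, with the sizes recorded at each step. Note that
$A\geq4$ and $3\leq y_J\leq13/4$. Put
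$$
\zeta_j=iy_j,\qquad M_j=\exp(10^jA),
$$
so that $M_{j+1}=M_j^{10}$ and $M_j\geq e^4$.

\subsection{Decomposition of the step function}

For $0\leq j<J$ let
$$
g_j(\zeta)=\frac1{2\pi i}\int_{\zeta_{j+1}}^{\zeta_j}
\frac{d\tau}{\tau-\zeta},\qquad g=\sum_{j<J}g_j,
$$
the integral being taken along the segment. Cauchy's formula for the right
half of the disc of radius $y_J$ gives
\begin{equation}\label{eq:cauchy}
\sigma(\zeta)=g(\zeta)-g(-\zeta)+H(\zeta)
\qquad(|\zeta|<3,\ \re\zeta\neq0).
\end{equation}
Here $H$ is the Cauchy integral over the half circle. It is holomorphic for
$|\zeta|<3$, and $|H|\leq2$ for $|\zeta|\leq2$.

\subsection{Displacement of the pole}

\begin{lem}\label{lem:push}
There are functions $R_0=0,R_1,\dots,R_J$, where $R_j$ is a polynomial in
$1/(\zeta-\zeta_j)$ without constant term, such that
\begin{align}
|R_j(\zeta)|&\leq M_j
&&\text{if }|\zeta-\zeta_j|\geq\eta_j,\label{eq:size}\\
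|R_{j+1}(\zeta)-R_j(\zeta)-g_j(\zeta)|&\leq M_j^{-2}
&&\text{if }|\zeta-\zeta_{j+1}|\geq4\eta_j.\label{eq:error}
\end{align}
\end{lem}

\begin{proof}
Suppose that $R_j$ has been constructed. If
$|\zeta-\zeta_{j+1}|\geq2\eta_j$, then $\zeta$ is at distance at least
$\eta_j$ from the segment $[\zeta_j,\zeta_{j+1}]$. On this region $R_j+g_j$
is holomorphic, vanishes at infinity, and is bounded by $M_j+1\leq2M_j$. So
it has a Laurent expansion
$$
R_j(\zeta)+g_j(\zeta)=\sum_{k\geq1}c_k(\zeta-\zeta_{j+1})^{-k},\qquad
|c_k|\leq2M_j(2\eta_j)^k .
$$
Choose the integer $p$ with $2M_j^3\leq2^p<4M_j^3$, and let $R_{j+1}$ be
the sum of the first $p$ terms. If $|\zeta-\zeta_{j+1}|\geq4\eta_j$, the
remainder is at most $2M_j2^{-p}\leq M_j^{-2}$. If
$|\zeta-\zeta_{j+1}|\geq\eta_{j+1}\geq\eta_j/2$, then
$$
|R_{j+1}(\zeta)|\leq2M_j\sum_{k=1}^p4^k\leq43M_j^7\leq M_{j+1}.\qedhere
$$
\end{proof}

\subsection{Construction of the polynomial}

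The function
$$
S(\zeta)=R_J(\zeta)-R_J(-\zeta)+H(\zeta)
$$
is holomorphic for $|\zeta|<3$. By \eqref{eq:size}, $|S|\leq3M_J$ for
$|\zeta|\leq2$. Let $q$ be the least integer with $2^q\geq6M_Je^A$, and let
$s$ be the Taylor polynomial of $S$ of order $q$ at $0$. Then
$$
\deg s\leq q\leq10^{J+1}A,\qquad
|s-S|\leq3M_J2^{-q}\leq\tfrac12e^{-A}\quad\text{on }\D .
$$
In particular $|s|\leq4M_J$ on $\D$, and (iii) follows.

\medskip
If $\zeta\in\D\setminus V$, then \eqref{eq:error} holds at $\zeta$ and at
$-\zeta$ for every $j<J$. Summing over $j$,
$$
|R_J(\pm\zeta)-g(\pm\zeta)|\leq\sum_jM_j^{-2}\leq2e^{-2A}\leq\tfrac14e^{-A}.
$$
Together with \eqref{eq:cauchy}, this proves (i).

\medskip
Finally, let $\zeta\in\D\cap V$, and let $j$ be the largest index with
$\zeta\in V_j$. The set $V_{J-1}$ does not meet $\D$, so $j\leq J-2$. Let
$\xi=\pm\zeta$. This point lies outside $V_k$ for every $k\geq j+1$. In
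particular
$$
|\xi-\zeta_{j+2}|\geq4\eta_{j+1}\geq\max\{\eta_{j+2},\,2^{-j}/A\},
$$
so that $|R_{j+2}(\xi)|\leq M_{j+2}$. By \eqref{eq:error},
$$
|R_J(\xi)|\leq M_{j+2}+1+\Bigl|\sum_{k=j+2}^{J-1}g_k(\xi)\Bigr| .
$$
The last sum equals $1/(2\pi i)$ times the principal logarithm of
$(\zeta_{j+2}-\xi)/(\zeta_J-\xi)$. The numerator and the denominator both
have modulus between $2^{-j}/A$ and $5$. The sum is therefore at most
$(\pi+\log(5\cdot2^jA))/(2\pi)\leq M_{j+2}$ in modulus. Hence
$$
|s(\zeta)|\leq2(2M_{j+2}+1)+3\leq M_{j+3},
$$
which is (ii). This proves Proposition~\ref{prop:step}. \qed

\end{document}
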